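# Displacing toric fibres by nodal slides

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fukaya, Oh, Ohta and Ono conjectured that bulk-deformed Floer cohomology detects every non-displaceable Lagrangian fibre of a closed toric manifold. We prove this in dimension four, where we compute the displacement energy of every fibre. The proof uses Symington's idea of forgetting the torus action and deforming the Lagrangian fibration. We also show that the conjecture fails in every dimension $2n\ge 6$.

## 1. Introduction

Let $(X,\omega)$ be a closed symplectic toric $2n$-manifold with moment polytope
$$\Delta=\{u:\ell_i(u)=\langle v_i,u\rangle+\kappa_i\ge 0,\ 1\le i\le N\},$$
where the $v_i$ are the primitive inward normals of the facets. All lengths are lattice lengths, and the sphere over an edge of length $a$ has area $a$. Let $L_u$ be the Lagrangian torus over $u\in\operatorname{int}\Delta$. Its displacement energy $e(L_u)\in(0,\infty]$ is the infimum of $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$ over the Hamiltonians that displace it. Put
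$$F=\min_i\ell_i,\qquad M=\max F,\qquad \Delta_t=\{F\ge t\},$$
$$\Theta(u)=\min\Big\{\ell_i(u)\ :\ v_i\notin\operatorname{span}_{\mathbb R}\{v_j: j\ne i,\ \ell_j(u)\le \ell_i(u)\}\Big\},$$
with $\min\emptyset=\infty$. The *caustic* is the set where at least two of the $\ell_i$ equal $F$.

The condition $\Theta(u)=\infty$ says that the generalized leading term equation of [FOOO2] is solvable. This is the criterion for $L_u$ to have non-zero Floer cohomology, over the complex Novikov field, after some bulk deformation (see also [KL] and [ABM, §4.1]). Such fibres are non-displaceable. Fukaya, Oh, Ohta and Ono conjectured that this Floer cohomology detects all non-displaceable fibres [FOOO1, Remark 5.8].

### Previous results

- McDuff [Mc] introduced probes and proved the conjecture for monotone toric manifolds of dimension at most six. She also found Delzant polygons with open sets of fibres that no probe displaces.
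- Abreu, Borman and McDuff [ABM] introduced extended probes and settled the Hirzebruch surfaces. Open sets of undecided fibres remained. They restate the conjecture and note that their methods cannot prove it "even in four dimensions".
- Brendel [Br] showed that $e(L_u)\ge F(u)$, and that probes give upper bounds for $e$.
- The best general result in dimension four is due to Schmitz [Sch, Theorem C]: $e(L_u)=F(u)$ if $u$ is off the caustic and $F(u)<M/2$. He remarks that the second hypothesis could be dropped in the examples he examined.

### New results

**Theorem A.** *In every closed symplectic toric four-manifold, $e(L_u)=\Theta(u)$ for all $u\in\operatorname{int}\Delta$. In particular, the Fukaya–Oh–Ohta–Ono conjecture holds in dimension four.*

Lemma 3.4 makes this explicit. The non-displaceable fibres lie over a finite set together with at most one segment, and $e(L_u)=F(u)$ at all but finitely many points outside $\Delta_M$.

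**Theorem B.** *Let $X=\mathbb P(\mathcal O\oplus\mathcal O(2))\to\mathbb{CP}^2$ have the polytope given by*
$$\ell_1=3+x,\quad \ell_2=3+y,\quad \ell_3=3-x-y+2z,\quad \ell_4=4+z,\quad \ell_5=5-z.$$
*For $-1<s<2/5$, the fibre over $(2s,2s,3s)$ is non-displaceable, although its Floer cohomology over the complex Novikov field vanishes for all bulk deformations. The same holds for its product with equators in any number of spheres of area $20$. So the conjecture fails in every dimension $2n\ge6$.*

### Method

For Theorem A we keep $L_u$ fixed and change the fibration around it by Symington's nodal trades and slides [Sy], until a long probe passes through it. Clearing a probe by nodal slides appears in [BHS]. Section 4 adapts Schmitz's canonical form and his twisting of its level sets [Sch], which build on the wave fronts of [MS].

The difficulty is that a probe for a fibre with $F(u)\ge M/2$ must climb, turn and descend without meeting itself. Proposition 5.1 achieves this by distributing the nodes between the two sides of the probe, and Section 6 finds a suitable turn for every fibre.

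Theorem B uses Floer theory over a field with a $2$-adic valuation. Related effects of integral or torsion coefficients appear in [AK] and [TV].

## 2. Results used for Theorem A

**(K1) Nodal slides and trades** ([Sy, §6.1]; see also [Sch, Remark 2.20, Theorems 2.27 and 2.30]). Let $\pi:X\to B$ be an almost toric fibration. Let $\sigma\subset\operatorname{int}B$ be an embedded segment of the eigenline of a node. Assume that $\sigma$ starts at that node, has primitive direction $w$, and contains no other node.

Sliding the node along $\sigma$ gives a base $B'$ with the same underlying space and the same integral affine structure off $\sigma$. In the old charts, a straight line of $B'$ crossing the *trail* $\sigma$ changes direction by
$$m\longmapsto m+|\det(w,m)|\,w. \tag{1}$$
For any neighbourhood $U$ of $\sigma$, there is an almost toric fibration $X\to B'$ that agrees with $\pi$ over $B\setminus U$. A nodal trade is described in the same way, with $\sigma$ starting at a vertex and $w$ the sum of the two primitive edge vectors.

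We say that $(B,b)$ *represents* $L\subset X$ if $L$ is the regular fibre over $b$ of some almost toric fibration $X\to B$. Slides and trades that avoid $b$ preserve this property.

**(K2) Probes** ([Mc, Lemma 2.4], [Br, Proposition 3.4], [BHS, §4]). Let $(B,b)$ represent $L$. Suppose an embedded straight segment of length $l$ contains no node, starts at an interior point of an edge in an integrally transverse direction, and otherwise lies in $\operatorname{int}B$. If $b$ lies on it at distance $d<l/2$ from the start, then $e(L)\le d$.

Indeed, a neighbourhood of its preimage is a disc of area $l$ times an annulus, and one displaces a circle of area $d$ in the disc.

**(K3) Energy bound** ([FOOO1, §§4–5, in particular Theorem 5.11], [FOOO3, Theorem 7.2]). In a Fano toric manifold, if $\sum_i q^{\ell_i(u)}v_i\equiv0 \pmod{q^a}$, then $e(L_u)\ge a$. Here $q$ is the Novikov variable. We only need this for products of spheres.

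**(K4) Non-displaceability** (Woodward; see [WW, Theorem 1.1]). Suppose there are elements $\xi_i$ of the complex Novikov field, of valuations $\ell_i(u)$, with $\sum\xi_iv_i=0$. Then $L_u$ is non-displaceable.

## 3. Wave fronts

In Sections 3–6 we take $n=2$. Let $E$ be an edge of a Delzant polygon. Denote the data of its two neighbours by $v^\pm,\ell^\pm$, and define $k_E\in\mathbb Z$ by
$$v^-+v^+=(2-k_E)v_E .$$
We use two standard facts. Moving all edges inward by $t$ changes the length of $E$ by $-k_Et$. Also, $\sum k_E=12-\#\{\text{edges}\}$.

**Lemma 3.1.** *There is a finite set of* critical times *in $(0,M)$ with the following properties.*

(a) *Between critical times, $\Delta_t$ is Delzant with constant normal fan. The polygon $\widehat\Delta_t=\{\ell_E\ge0: E\text{ an edge of }\Delta_t\}$ has the same fan. If its edge lengths are $a_E>0$, those of $\Delta_t$ are $a_E-k_Et$.*

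(b) *At a critical time $c$, some pairwise non-adjacent edges shrink to points, called* collapse points. *Each such edge has $a_E=c$ and $\ell_E=\ell^-+\ell^+-c$.*

(c) *If $F(u)=h<M$, the number of $i$ with $\ell_i(u)=h$ is three at a collapse point, two at any other vertex of $\Delta_h$, and one otherwise.*

*Proof.* Statement (a) holds until some length vanishes, say at time $c<M$. Consider a maximal chain of vanishing edges, with normals $v_1,\dots,v_r$ and with neighbours $v_0,v_{r+1}$. The corresponding functions all equal $c$ at one point of $\Delta_c$ and exceed $c$ in its interior. Hence these normals lie in an open half-plane.

This gives $2-k_E>0$ along the chain. The edges shrink, so $k_E=1$. If $r\ge2$, then $v_0+v_2=v_1$ and $v_1+v_3=v_2$. Thus $v_0+v_3=0$, which is impossible. This proves (b).

For $t>c$, the inequalities $\ell^\pm\ge t$ imply $\ell_E>t$, so $E$ can be discarded. Discarding $E$ from $\widehat\Delta$ undoes a corner cut of size $c$ and leaves a Delzant polygon. Induction gives (a), and (c) follows. ∎

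For non-critical $T\in(0,M)$, let $P_T=\sum a_E$ be the perimeter of $\widehat\Delta_T$.

**Lemma 3.2.** *Let $T\in(0,M)$ be non-critical.*

(a) *Let $c_1\ge\dots\ge c_r$ be the times below $T$ at which edges collapse, with multiplicity. Then $P_T-c_1-\dots-c_{j-1}>2c_j$ for every $j$.*

(b) *If $T<c\le M$ and $(T,c)$ contains no critical time, then $P_T>3c$, and $P_T-a_E>2c$ for every edge $E$ of $\Delta_T$.*

*Proof.* (a) The polygon $\Delta$ is obtained from $\widehat\Delta_T$ by successive corner cuts of sizes $c_1,\dots,c_r$. After the $j$-th cut the perimeter is $P_T-c_1-\dots-c_j$, and one edge has length $c_j$.

(b) If $k_E\le0$, then $v_E$ lies in the convex hull of $0,v^-,v^+$, so it is not a vertex of the convex hull of all the normals. Hence at least three edges have $k_E\ge1$. Each of them has $a_E\ge k_Ec\ge c$. If there is a fourth edge, both strict inequalities follow. In a triangle every $k_E$ equals $3$, and they follow again. ∎

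**Lemma 3.3.** *Let $t<M$ exceed all critical times. Then $P_t\ge6M$, and one of the following holds.*

(a) *$\Delta_M$ is a point, and every edge of $\Delta_t$ has length at most $3(M-t)$.*

(b) *In suitable coordinates $\Delta_M=[0,R]\times\{0\}$ with $R>0$. There are two* long *edges, with $\ell=M\pm y$. At each end they are joined either by one edge of length $2(M-t)$ (type A), or by two edges of length $M-t$ (type B). The normals of these short edges have first coordinate $\pm1$. The long edges have lengths $R+k(M-t)$ and $R+k'(M-t)$, where*
$$k+k'=4-\#\{\text{ends of type B}\}.$$

*Proof.* If $\Delta_M$ is a point, then $\Delta_t$ is a multiple of one of the five monotone polygons. These have at most six edges, all with $k_E\le3$.

Otherwise $\Delta_M$ is a segment, and exactly two edges, both parallel to it, keep positive length. The normals of the chain vanishing at the left end have positive first coordinate. If the chain is a single edge, then $k_E=2$. If not, the argument of Lemma 3.1 gives $k_E=1$ along the chain and $v_0+v_3=0$, so the chain has two edges. The right end is the same.

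Every short edge is adjacent to a long one, which gives the claim about normals. The formula for $\sum k_E$ gives $k+k'$. In both cases there are at most six edges, so $P_t\ge M\sum k_E\ge 6M$. ∎

**Lemma 3.4.** *The value $\Theta(u)$ is finite in exactly two cases.*

(i) *$F(u)<M$ and $u$ is not a collapse point. Then $\Theta(u)=F(u)$.*

(ii) *$\Delta_M$ is a segment and $u$ lies on it at distance $z<R/2$ from an end of type A. Then $\Theta(u)=M+z$. This is also the least value of $\ell_i(u)$ after the two long edges are omitted.*

*Proof.* For $F(u)<M$, use Lemma 3.1. At a collapse point, any two of the three closest normals span $\mathbb R^2$. Elsewhere the closest normals are independent.

Let $F(u)=M$. An edge that collapses before time $M$ has $v_E=v^-+v^+$ and $\ell_E(u)>\ell^\pm(u)$. At most one of its neighbours is long. Deleting these edges in order of collapse therefore changes neither $\Theta(u)$ nor the minimum in (ii).

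If $\Delta_M$ is a point, each remaining normal lies in the span of the others, so $\Theta(u)=\infty$. If $u=(z,0)$ lies on a segment, the remaining values are $M$ for the long edges, $M+z$ at the left end, and $M+R-z$ at the right end. Then $\Theta(u)$ is finite exactly when a single short edge attains $\min(M+z,M+R-z)$. ∎

## 4. Almost toric collars

Write $C_t=\partial\Delta_t$. For non-critical $T\in(0,M)$ we construct an almost toric base $B_T$ with underlying space $\Delta$.

Trade each vertex for a node, and slide the nodes up the caustic to the vertices of $\Delta_T$. Near an edge of the caustic there are integral affine coordinates with $F=\min(x,y)$, and the node moves in direction $(1,1)$. By (1), the direction $(-1,0)$ continues across the trail as $(0,1)$. So behind the node the level sets become straight, and $F$ becomes integral affine.

At a collapse point two nodes meet, and we proceed as follows. Choose coordinates with $F=c+\min(x,y,x+y)$. The nodes arrive along the negative coordinate axes.

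1. Slide the node on the $y$-axis through the origin to $(0,\varepsilon)$, and leave it there. Its eigenline runs along $C_c$.
2. Slide the other node through the origin. By (1), its direction changes from $(1,0)$ to $(1,1)$, so it continues up the caustic.

Now $F$ is affine across all three edges of the caustic. It is also affine across the positive $y$-axis, since a shear along that axis preserves $x$.

Thus $B_T$ has a node at each vertex of $\Delta_T$, and one node on $C_c$ for each edge collapsing at a time $c<T$. The affine structure on $\operatorname{int}\Delta_T$ is unchanged. On $\{F<T\}$, away from the nodes, $F$ is integral affine with primitive differential. Lengths along each $C_t$ are unchanged. By (K1), with $\varepsilon$ small,
$$(B_T,u)\text{ represents }L_u\text{ if }F(u)>T\text{ or if }u\text{ is off the caustic.}\tag{2}$$

**Definition.** A *$T$-base* is an almost toric base on the space $\Delta$ such that:

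- it agrees with $B_T$ off the critical circles $C_c$, $c<T$;
- $F$ is integral affine on $\{F<T\}$ away from the nodes;
- each $C_c$ with $c<T$ carries one node for each edge collapsing at time $c$.

The eigenline of a node on $C_c$ is $C_c$ itself. Sliding such nodes takes $T$-bases to $T$-bases.

The critical circles cut $\{F<T\}$ into annuli. The universal cover of each has integral affine coordinates $(s,t)$, where $t=F$ and $s$ measures length along $C_t$. In particular, on such an annulus, the distance along $C_t$ between two transverse straight lines is an affine function of $t$.

**Lemma 4.1.** *Let $u$ be off the caustic, let $h=F(u)$, and suppose there is a first critical time $c>h$. Orient $C_h$, and let $u_k$ be the point obtained by moving $u$ a distance $k(c-h)$ backwards along it. For every integer $k\ge0$ and every $T\in(h,c)$, there is a $T$-base $B$ such that $(B,u_k)$ represents $L_u$.*

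*Proof.* Take $S$ slightly larger than $c$. Suppose $(B,u_k)$ represents $L_u$, where $B$ is an $S$-base equal to $B_S$ on $\{F>h\}$. For $k=0$ this holds by (2).

Slide each node on $C_c$ forward to the initial position of the next one. If there is only one, it makes a full turn. The trails cover $C_c$ once. By (1), an old chart $(s,t)$ at a regular point of $C_c$ is replaced by $(s-(c-t)_+,\,t)$. Call the new base $B'$.

Let $\Psi:\Delta\to\Delta$ move each point of $C_t$ backwards by $(c-t)_+$. By the formula for the charts, $\Psi$ identifies $B'$ with $B_S$ on $\{F>h\}$. It is also an affine automorphism of each annulus described above. So $\Psi_*B'$ is an $S$-base equal to $B_S$ on $\{F>h\}$. Composing the fibration with $\Psi$ shows that $(\Psi_*B',u_{k+1})$ represents $L_u$.

Finally, undo the slides that lead from $B_T$ to $B_S$. They take place in $\{F\ge T\}$, so they avoid $u_k$. ∎

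## 5. From chords to probes

Fix a non-critical $T\in(0,M)$. A *chord* is a directed segment $\gamma\subset\Delta_T$ from $p\in C_T$ to $p'\in C_T$, with primitive direction $m$, such that:

- $p$ is an interior point of an edge, and $\langle v,m\rangle=1$ for that edge;
- $\langle v,m\rangle=-1$ for every edge containing $p'$.

If $p'$ is a vertex, then $\gamma$ lies on the eigenline of the node at $p'$.

For $t\le T$ close to $T$, the Euclidean line through $\gamma$ cuts $C_t$ into two arcs. Their lengths $w_1(t),w_2(t)$ are affine in $t$, and we extend them to affine functions on $\mathbb R$. By Lemma 3.1(a),
$$w_1(0)+w_2(0)=P_T .$$
Call $\gamma$ *good* if $w_1(0)>0$ and $w_2(0)>0$.

In a $T$-base, continue $\gamma$ straight beyond both ends, following the eigenline if $p'$ is a node. Along these two *legs*, $F$ decreases at unit speed. They are defined at least down to the level $T_-$, where $T_-$ is the last critical time below $T$, or $0$ if there is none. The *first leg* is the one at $p$.

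**Proposition 5.1.** *Let $\gamma$ be a good chord, and let $(B,b)$ represent $L$, where $B$ is a $T$-base. Suppose that one of the following holds:*

- *$b$ is on the first leg, $F(b)\ge T_-$, and $d=F(b)$;*
- *$b$ is in the interior of $\gamma$, and $d=T+|pb|$.*

*If $2d<2T+|\gamma|$, then $e(L)\le d$. In the first case this inequality is automatic.*

*Proof.* **Step 1: assign the nodes to the two sides.** Let $c_1\ge\dots\ge c_r$ be as in Lemma 3.2(a). Start with the positive numbers $w_1(0),w_2(0)$. For $j=1,\dots,r$ in turn, subtract $c_j$ from the larger of the two current numbers. Their sum before step $j$ exceeds $2c_j$, so both stay positive.

This gives a partition $\{1,\dots,r\}=I_1\sqcup I_2$ for which the functions
$$w_i^*(t)=w_i(t)-\sum_{j\in I_i}(c_j-t)_+$$
are positive at $0$. They are concave and positive at $T$, so they are positive on $[0,T]$.

**Step 2: extend the legs.** We arrange that the legs reach the boundary and cut each $C_t$ into arcs of lengths $w_i^*(t)$. This already holds for $t\ge T_-$.

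Suppose it holds down to a critical level $c$. The legs meet $C_c$ in two distinct points. Slide the nodes of $C_c$ so that the interior of the $i$-th arc contains exactly $\#\{j\in I_i:c_j=c\}$ of them. This changes nothing in $\{F>c\}$. If $b\in C_c$, then $b$ is the regular point where the first leg arrives, and all the slides can be made in the interval $C_c\setminus\{b\}$.

The legs now continue across $C_c$. Consider an arc containing $k$ nodes. Take a chart $(s,t)$ at its right end, and continue it along both sides of the arc. In this chart the affine structure is the one obtained by sliding $k$ nodes into the arc from the left. The right leg is straight, and by (1) the descending direction of the left leg changes by $(k,0)$.

So below $C_c$, the length of the arc is its previous affine function minus $k(c-t)$. This is the missing triangle of an almost toric blow-up [Sy, §5.4]. The lengths therefore equal $w_i^*(t)$ down to the next critical level, or to the boundary.

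**Step 3: apply the probe.** Each leg is embedded because $F$ is monotone along it. The legs are disjoint because $w_i^*>0$. Together with $\gamma$ they form an embedded straight segment of length $2T+|\gamma|$. It starts integrally transverse to the boundary, since $dF=1$ on its primitive direction there. The point $b$ lies at distance $d$ from the start.

The only possible node on the segment is $p'$, and in that case the segment is its eigenline. Slide this node down the second leg until its distance from the start exceeds $2d$. The slide avoids $b$. Now (K2) gives $e(L)\le d$. ∎

## 6. Proof of Theorem A

### The upper bound

Let $\Theta(u)<\infty$ and $h=F(u)$. By Lemmas 3.1(c) and 3.4 there are four cases. In each we find a good chord and apply Proposition 5.1 with $d=\Theta(u)$.

**Case 1: $u$ is off the caustic, and there is a critical time above $h$.**

Let $c$ be the first such time, and let $E$ collapse at time $c$. Use the functions of its two neighbours as coordinates $x,y$. For $h\le t\le c$, the edge $E$ of $\Delta_t$ joins $(t,c)$ to $(c,t)$. Measure position on $C_t$ from $(c,t)$, going away from $E$.

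An infinite progression with step $\pm(c-h)$ meets the interval $(0,c-h]$ modulo the length of $C_h$. So some point $u_k$ of Lemma 4.1 has position $\delta\in(0,c-h]$. Put $\eta=h+\delta\le c$, and take $T\in(h,\eta)$ close to $\eta$.

The neighbours of $E$ have positive length at time $\eta$. Hence the line $x+y=c+\eta$ gives a chord from $(c+\eta-T,\,T)$ to $(T,\,c+\eta-T)$. The arc containing $E$ has length
$$w_1(t)=(c-t)+2(\eta-t).$$
Thus $0<w_1(0)\le3c<P_T$ by Lemma 3.2(b), and the chord is good.

Near level $T$, the first leg has position $\eta-t$. The reference curve $t\mapsto(c,t)$ is the trail of a node, so it is straight. The formula for the position therefore persists down to $t=h$, and the first leg passes through $u_k$. Lemma 4.1 and Proposition 5.1 give $e(L_u)\le h$.

**Case 2: $u$ is off the caustic, and there is no critical time above $h$.**

Put $\tau=M-h$, and let $E$ be the edge of $\Delta_h$ containing $u$. It suffices to find, for some $T\in(h,M)$, a good chord that starts on $E$ and whose Euclidean line contains $u$. Indeed, the set where $\ell_E$ is the unique minimum is convex and contains $u$ and $p$. So the first leg in $B_T$ follows that line to $u$, and (2) and Proposition 5.1 give $e(L_u)\le h$.

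*(a) Suppose $u$ has distance $\delta<2\tau$ from an endpoint of $E$.* Use the two edges at that vertex as coordinates, so that $u=(h+\delta,h)$. Put $\eta=h+\delta/2<M$. For $T$ just below $\eta$, the line $x+y=2\eta$ gives a chord with $w_1(t)=4(\eta-t)$. It is good because $4\eta<6M\le P_T$.

If (a) does not apply, then $E$ has length at least $4\tau$. By Lemma 3.3, $\Delta_M=[0,R]\times\{0\}$ and $E$ is long. We may write $u=(x_0,-\tau)$.

*(b) Suppose $z=x_0+j\tau\in(0,R)$ for some integer $j$.* For $T$ close to $M$, the line through $u$ with direction $(j,1)$ gives a chord joining the long edges. The two arcs have lengths
$$2z+\alpha(M-t)\qquad\text{and}\qquad 2(R-z)+\alpha'(M-t).$$
Here $\alpha,\alpha'$ equal $4$ at an end of type A and $3$ at an end of type B. So the chord is good.

*(c) Suppose neither (a) nor (b) applies.* Then $R\le\tau<M$. Let $k=k_E$ and $k'$ be as in Lemma 3.3. From $R+k\tau\ge4\tau$ we get $k\ge3$. The other long edge has length $R+k'M>0$ in $\widehat\Delta_T$, so $k'\ge0$. Hence $k\le4$, at least one end has type A, and both do if $k=4$.

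After a reflection and a shear, the left end has type A with $\ell=M+x$. Then $E$ is given by $-\tau\le x\le R+(k-1)\tau$. Since (a) fails,
$$0\le x_0-\tau\le R+(k-4)\tau .$$
Since (b) fails, either $x_0=\tau$, or $k=4$ and $x_0=R+\tau$. In the second case $u$ has distance $2\tau$ from the right endpoint of $E$, and we exchange the two ends. So we may assume $u=(\tau,-\tau)$.

Take $T\in(h,M)$ and put $\sigma=M-T$. The line $x+y=0$ gives a chord from $(\sigma,-\sigma)$ to the vertex $(-\sigma,\sigma)$. It has $w_1(t)=4(M-t)$, and it is good because $4M<P_T$.

**Case 3: $h<M$, and $u$ is a vertex of $\Delta_h$ but not a collapse point.**

Use the two edges at $u$ as coordinates, so that $u=(h,h)$. Let $E$ be the edge $y=h$ of $\Delta_h$, and let $l>0$ be its length. Take $T$ just below $h$, and consider the line $y=h$ with direction $(1,0)$.

It enters $\Delta_T$ at $(T,h)$, an interior point of the edge $x=T$. It leaves through the other neighbour $E'$ of $E$ in $\Delta_T$, whose normal has the form $(-1,j)$. If $E'$ does not collapse at time $h$, the exit point is interior to $E'$. If it does, the exit point is the vertex between $E'$ and the next edge, whose normal is $(-1,j-1)$.

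In both cases we obtain a chord, with
$$w_1(t)=a_E-k_Et+2(h-t).$$
It is good because $a_E+2h<P_T$, by Lemma 3.2(b). The point $u$ lies on it with $d=h$, and $2T+|\gamma|=2h+l$. So (2) and Proposition 5.1 give $e(L_u)\le h$.

**Case 4: $u=(z,0)\in\Delta_M$, where $z<R/2$ and the left end has type A.**

Take $T$ close to $M$. The line $y=0$ enters $\Delta_T$ at the midpoint of the left edge. It leaves at the midpoint of the right edge (type A) or at the common vertex of the two right edges (type B). So it gives a chord.

Each arc consists of a long edge and two pieces of length $M-t$, so the chord is good. Here $d=M+z$ and $2T+|\gamma|=2M+R>2d$. Hence $e(L_u)\le M+z$.

### The lower bound

Suppose $\Theta(u)=\infty$. For each $i$, choose a relation $\sum_j r_{ij}v_j=0$ with $r_{ii}=1$, and with $r_{ij}=0$ whenever $\ell_j(u)>\ell_i(u)$. For generic $g_i\in\mathbb C$, the elements
$$\xi_j=\sum_i g_i\,q^{\ell_i(u)}r_{ij}$$
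have valuations $\ell_j(u)$ and satisfy $\sum\xi_jv_j=0$. By (K4), $e(L_u)=\infty$.

For finite $\Theta(u)$ we use reduction, as in [AM] and [Br]. Suppose $X$ is the reduction of $Y$ by a torus acting freely on a compact level set, and let $\widetilde L$ be the preimage of $L_u$. Normalize a displacing Hamiltonian to vanish at a chosen point. Pull it back to the level set, extend it invariantly, and cut it off. The result displaces $\widetilde L$ and has the same norm. So $e(L_u)\ge e(\widetilde L)$.

In case (i) of Lemma 3.4, take $Y=\mathbb C^N$ from Delzant's construction. Then $\widetilde L$ is a product of circles of areas $\ell_i(u)$. In case (ii), first reduce the two coordinates of the long edges. This gives $Y=S^2\times\mathbb C^{N-2}$, and those two circles become the equator.

Compactify each $\mathbb C$ to a large sphere, so that the product contains the support of the Hamiltonian. The two terms of the equator cancel in (K3). By Lemma 3.4, all other terms are divisible by $q^{\Theta(u)}$. Hence $e(L_u)\ge\Theta(u)$, which completes the proof of Theorem A. ∎

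## 7. Proof of Theorem B

For Fano manifolds, we extend (K4) to fields in which a prime may have positive valuation.

We use the Biran–Cornea pearl complex of a monotone Lagrangian over $\mathbb Z$, together with the standard transversality, gluing and orientation results for pearly trajectories with one Hamiltonian-perturbed component ([BC1], [BC2, Appendix A], [Z]). Our torus is not monotone for $\omega$. We apply these results through a second symplectic form for which it is monotone, and use $\omega$ for the energy estimates.

**Proposition 7.1.** *Suppose $\Delta$ has the normal fan of a monotone polytope. Let $K$ be a field of characteristic zero, complete for a non-archimedean valuation $\nu:K^*\to\mathbb R$. If $\xi_i\in K^*$ satisfy $\nu(\xi_i)=\ell_i(u)$ and $\sum\xi_iv_i=0$, then $L=L_u$ is non-displaceable.*

*Proof.* **Step 1: positivity.** Let $J_0$ be the toric complex structure. It admits an invariant monotone Kähler form $\omega_0$. After pulling $\omega_0$ back by an element of the complex torus, we may assume that $L$ is its monotone fibre.

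Let $\mathcal J$ be the set of $\omega_0$-compatible almost complex structures tamed by $\omega$. It is an open neighbourhood of $J_0$ among the $\omega_0$-compatible ones. For $J\in\mathcal J$, every non-constant $J$-disc on $L$ and every non-constant $J$-sphere has positive $\omega$-area and Maslov index at least $2$.

**Step 2: the differential vanishes.** Take a perfect Morse function on $L$ and a generic $J\in\mathcal J$. The pearl differential of the monotone Lagrangian $L\subset(X,\omega_0)$ is given by finitely many integer matrices $d_\beta$, indexed by $\beta\in H_2(X,L)$.

By [CO], $H_2(X,L)$ is free on classes $\beta_i$ with $\partial\beta_i=v_i$ and $\omega(\beta_i)=\ell_i(u)$. The count of Maslov two discs through a point is $\epsilon_i=\pm1$ in the class $\beta_i$, and zero in all other classes. Define a homomorphism $\rho:H_2(X,L)\to K^*$ by $\rho(\beta_i)=\epsilon_i\xi_i$. Then
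$$\nu(\rho(\beta))=\omega(\beta).$$

Put $d^\rho=\sum\rho(\beta)d_\beta$. On $H_{n-1}(L)$, it is given up to sign by intersection with $\sum\xi_iv_i=0$. These classes generate the homology of the torus under the intersection product. The Leibniz rule for the quantum product then gives $d^\rho=0$. This is the standard criterion for a monotone torus to be wide [BC2, §3].

**Step 3: displacement gives a null-homotopy.** Suppose $H$ displaces $L$ in $(X,\omega)$. Choose a smooth family of compactly supported functions $\chi_r:\mathbb R\to[0,1]$, $r\ge0$, monotone on each half-line. Require $\chi_0=0$, and $\chi_r=1$ on $[-r,r]$ for $r\ge1$. Consider finite-energy strips with boundary on $L$ satisfying
$$\partial_sw+J_{r,s,t}\big(\partial_tw-\chi_r(s)X_{H_t}(w)\big)=0. \tag{3}$$
Here $J_{r,s,t}\in\mathcal J$ is a generic, uniformly small perturbation of $J$. It equals $J$ at $r=0$, on the boundary, and outside the support of $\chi_r$. Each solution extends to a disc, and its energy is at most $\omega([w])+\|H\|$. The Hamiltonian term is compactly supported in the strip, so the local theory does not depend on which symplectic form defines $X_H$.

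Let $\mathcal N(x,y;\beta)$ be the space of pearly trajectories from $x$ to $y$, of total class $\beta$, in which one disc is replaced by a solution of (3) for some $r\ge0$. Its expected dimension is $|x|-|y|+\mu(\beta)+1$.

If $\omega(\beta)\le C$, the total energy is at most $C+\|H\|$. Since $H$ has no chord from $L$ to $L$, the integral $\int_0^1|\dot a-X_H(a)|^2dt$ has a positive lower bound over paths $a$ with endpoints on $L$. So $r$ is bounded as well, and Gromov compactness applies. In particular, only finitely many classes with $\omega(\beta)\le C$ occur.

By Step 1, deleting a sphere bubble or a side disc bubble lowers the expected dimension by at least two. The same holds for the usual reduction to simple, distinct discs. Exactly as in the monotone case, these degenerations do not occur in spaces of dimension at most one. Let $G_\beta$ be the integer matrix counting the zero-dimensional spaces.

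In a one-dimensional space, the ends where a disc splits along the trajectory cancel those where a gradient segment shrinks to a point. The remaining ends are Morse breakings and configurations with $r=0$. At $r=0$, equation (3) is translation invariant, so the only rigid configurations are the constant ones, with $x=y$ and $\beta=0$. With the usual signs,
$$\sum_\alpha\big(d_\alpha G_{\beta-\alpha}+G_{\beta-\alpha}d_\alpha\big)=\delta_{\beta,0}\,\mathrm{id}. \tag{4}$$

Integers have non-negative valuation, and only finitely many $G_\beta$ are non-zero below any area bound. Hence $G^\rho=\sum\rho(\beta)G_\beta$ converges over $K$. Now (4) gives $d^\rho G^\rho+G^\rho d^\rho=\mathrm{id}$, contradicting $d^\rho=0$. ∎

*Proof of Theorem B.* The polytope is a Delzant triangular prism. Replacing all five constants by $1$ gives a monotone polytope with the same fan. At $u=(2s,2s,3s)$ we have
$$\ell_1=\ell_2=\ell_3=a:=3+2s,\qquad b:=\min(\ell_4,\ell_5)=\min(4+3s,\,5-3s)>a .$$

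Scale the $2$-adic valuation of $\mathbb Q$ so that $\nu(2)=b-a$. Extend it to the rational function field $\mathbb Q(\xi_4,\xi_5)$ by the Gauss valuation
$$\nu\Big(\sum c_{jk}\,\xi_4^j\xi_5^k\Big)=\min_{j,k}\big(\nu(c_{jk})+j\ell_4(u)+k\ell_5(u)\big),$$
and let $K$ be the completion. Set
$$\xi_1=\xi_2=\xi_3=\tfrac12(\xi_5-\xi_4).$$
These elements have valuation $b-(b-a)=a$, and
$$\sum\xi_iv_i=(\xi_1-\xi_3,\ \xi_2-\xi_3,\ 2\xi_3+\xi_4-\xi_5)=0 .$$
By Proposition 7.1, $L_u$ is non-displaceable. For $s=0$ one can simply take $K=\mathbb Q_2$ and $\xi=(8,8,8,16,32)$.

Over the complex Novikov field, every bulk-deformed potential of $L_u$ has the form
$$q^a(c_1y^{v_1}+c_2y^{v_2}+c_3y^{v_3})+\text{terms of higher order},\qquad c_i\in\mathbb C^*,$$
by [FOOO2]. The vectors $v_1,v_2,v_3$ have determinant $2$, so they are independent over $\mathbb C$. The potential therefore has no critical point with coordinates of valuation zero, and the Floer cohomology vanishes.

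Independence of the closest normals persists under small changes of $u$ and of the $\kappa_i$. So $L_u$ is not a limit of fibres with non-zero Floer cohomology either.

For a product with spheres of area $20$, assign one further variable of valuation $10$ to all the new facets. Both arguments then apply unchanged. ∎

Theorem B concerns the invariants for which the conjecture was stated. We do not know whether the conjecture becomes true in higher dimensions once arbitrary non-archimedean coefficient fields are allowed.
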